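\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\UU{\mathcal U}
\def\cS{\mathcal S}
\def\AAA{\mathcal A}
\def\PPP{\mathcal P}
\def\fu{\mathfrak u}
\def\fs{\mathfrak s}
\def\fz{\mathfrak z}
\def\fh{\mathfrak h}
\def\eps{\varepsilon}
\def\ii{\mathrm i}
\def\hX{\widehat X}
\def\hm{\widehat\mu}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\DI}{DI}
\DeclareMathOperator{\Lag}{Lag}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{The dimension of Dirichlet improvable and badly approximable matrices}
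\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rational approximations to a real $m\times n$ matrix are measured by its Dirichlet constant and by its Lagrange constant. For all $m+n\geq3$ and all norms, we prove that the dimension of the set of matrices with Dirichlet constant at most $c$ is a continuous function of $c$. When $m+n$ is prime, we prove the same for the matrices with Lagrange constant at least $c$. In both cases the Hausdorff and packing dimensions agree. This answers a question of Yang and Zhu for equal weights, and a question of Simmons in prime dimension.
\end{abstract}

\maketitle

\section{Introduction}

How well a real number is approximated by rationals can be read from its continued fraction. In particular, a bound on the quality of approximation defines a set which is invariant under the Gauss map, and its dimension can be studied by symbolic dynamics.

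For a real $m\times n$ matrix $\alpha$ no comparable coding is known, but the approximation constants still make sense. Fix arbitrary norms on $\R^m$ and $\R^n$, both written $\|\cdot\|$. The \emph{Lagrange constant} and the \emph{Dirichlet constant} of $\alpha$ are
\begin{align*}
\Lag(\alpha)&:=\liminf_{\|q\|\to\infty}\ \|q\|^n\min_p\|\alpha q+p\|^m,\\
\Dir(\alpha)&:=\limsup_{Q\to\infty}\ Q^n\min_{0<\|q\|\leq Q}\ \min_p\|\alpha q+p\|^m,
\end{align*}
where $q\in\Z^n$ and $p\in\Z^m$. They define the sets of \emph{$c$-badly approximable} and of \emph{$c$-Dirichlet improvable} matrices
$$\Bad(c):=\{\alpha:\Lag(\alpha)\geq c\},\qquad \DI(c):=\{\alpha:\Dir(\alpha)\leq c\}.$$

For $m=n=1$, Moreira \cite{Mo} proved that the Hausdorff dimension of $\Bad(c)$ is continuous in $c$. Simmons \cite[Section 1.3]{Si} asked whether this is true for matrices. Das, Fishman, Simmons and Urba\'nski \cite[Question 5.5]{DFSU} asked how the Hausdorff and packing dimensions of $\DI(c)$ depend on $c$. The continuity of both functions is listed as open, already for vectors, by Yang and Zhu \cite{YZ}, who also allow weights.

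We assume throughout that $m+n\geq3$. Our first result settles the continuity question for Dirichlet improvable matrices.

\begin{theorem}\label{T:DI}
For all $m,n$ and all norms, the Hausdorff and packing dimensions of $\DI(c)$ are equal, and they depend continuously on $c\in[0,\infty)$.
\end{theorem}

The set $\DI(0)$ consists of the singular matrices, and by \cite{DFSU} its Hausdorff dimension is
$$\delta_0:=mn-\frac{mn}{m+n}.$$
So the sets $\DI(c)$ are always large, and the proof makes use of this. The dimension of $\Bad(c)$ has no such lower bound, and to treat its small values we need an arithmetic argument.

\begin{theorem}\label{T:Bad}
If $m+n$ is prime, then for all norms the Hausdorff and packing dimensions of $\Bad(c)$ are equal, and they depend continuously on $c\in(0,\infty)$. For arbitrary $m,n$, the same is true of their maxima with $\delta_0$.
\end{theorem}

For instance, the first statement applies to simultaneous approximation in $\R^2$, $\R^4$, $\R^6$ and $\R^{10}$, and to $2\times3$ matrices. It implies that the dimension of $\Bad(c)$ takes every value in $(0,mn)$, and that it tends to zero as $c$ approaches the supremum of $\Lag$, although this supremum is in general unknown. Both theorems also show that the dimensions do not change if the sets are defined by strict inequalities, for $c>0$.

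These are statements about the orbits of a partially hyperbolic system which avoid a hole, and for such systems continuity can fail. If we multiply a full shift by an irrational rotation and remove an arc from the circle, then the entropy of the surviving set collapses as soon as the arc is nonempty. The main task is to show that the center direction of our system never behaves like this rotation.

\subsection{History}
The badly approximable matrices have full dimension, by work of Jarn\'\i k and Schmidt \cite{Sc}. The rate at which $\dim\Bad(c)$ tends to $mn$ as $c\to0$ was found by Hensley \cite{He} for $m=n=1$. For matrices it was estimated by Broderick and Kleinbock \cite{BK} and determined by Simmons \cite{Si}. Moreira's continuity theorem has been extended to generic conservative horseshoes on surfaces \cite{CMM}.

The study of $\DI(c)$ goes back to Davenport and Schmidt \cite{DS}. The dimension of singular vectors was computed by Cheung \cite{Ch} and by Cheung and Chevallier \cite{CC}. For matrices, the upper bound $\delta_0$ is due to Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and the lower bound to \cite{DFSU}. For vectors, the order of $\dim\DI(c)-\delta_0$ as $c\to0$ is given in \cite{CC} and \cite{YZ}.

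These higher-dimensional estimates concern small $c$. There has also been progress on the sets of values of the two constants. Agin and Weiss \cite{AW} proved that the values of $\Dir$ fill an interval, and Kleinbock \cite{Kl} that the values of $\Lag$ are dense in one. Cheung, Wang and Zhang \cite{CWZ} found a Hall ray for vectors in the plane, by controlling the center direction over an explicit horseshoe.

\subsection{The techniques}
We work with a diagonal flow on the space of lattices. For a given $c$ we know almost nothing about the surviving orbits, so we start from an arbitrary ergodic measure $\mu$ carried by them. We call $\mu$ \emph{nondegenerate} if its leafwise measures span the stable and the unstable directions.

\begin{enumerate}
\item Typical orbits of a nondegenerate measure approach the boundary of the hole at a subexponential rate (Proposition \ref{P:slow}). For a hyperbolic system, Katok's horseshoe construction \cite{Ka} would now finish the proof.
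\item In our system, each concatenation of two orbits leaves an error in the center direction, which never decays. We call it the \emph{drift}. We prove that the total drift of a suitable random sequence of concatenations has a Lipschitz density (Proposition \ref{P:smooth}). The cancellation comes from a fractal uncertainty principle, proved by Dolgopyat's method \cite{Do} as in \cite{DJ} and \cite{BLT}, but without assuming any uniform regularity of the measures.
\item A bounded number of further concatenations moves the region where this density is positive over the identity (Proposition \ref{P:steer}). Hence the drift can be cancelled, and we obtain a set of orbits of almost the same entropy which stay at a definite distance from the hole (Theorem \ref{T:approx}).
\end{enumerate}

To apply this, we need to know that the relevant measures are nondegenerate.

\begin{enumerate}
\item At precision $2^{-N}$, most of a degenerate measure is covered by subexponentially many local orbits of a proper subgroup (Lemma \ref{L:trap}).
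\item By linear algebra, this forces its dimension to be at most $\delta_0$, which gives Theorem \ref{T:DI}.
\item If $m+n$ is prime and the measure has compact support, then its returns to these local orbits generate a number field, and there are too few units to produce entropy. This gives Theorem \ref{T:Bad}. The use of heights here is modeled on effective closing lemmas, such as the one in \cite{EMV}.
\end{enumerate}

\subsection{The drift}\label{S:drift}
It may help to see the basic computation first. Let
$$u(\xi):=\begin{pmatrix}I&\xi\\0&I\end{pmatrix},\qquad s(\eta):=\begin{pmatrix}I&0\\ \eta&I\end{pmatrix},$$
where $\xi\in\fu:=M_{m\times n}(\R)$ and $\eta\in\fs:=M_{n\times m}(\R)$. These are the unstable and stable groups. If we move a lattice along its stable leaf and then along its unstable leaf, we multiply it by
$$u(\xi)s(\eta)=\begin{pmatrix}I+\xi\eta&\xi\\ \eta&I\end{pmatrix}.$$
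To reach the same point with the two moves in the opposite order, we need a block diagonal correction, whose main term is the bracket
$$[\xi,\eta]=\diag(\xi\eta,-\eta\xi).$$
Quadrilaterals of this kind have been used to move in the center direction since the work of Brin \cite{Br}. Here their corners must be typical for $\mu$, and we exploit the fact that the correction is bilinear.

\subsection{Composite dimensions}
When $m+n$ is composite, the flow can preserve closed orbits of proper subgroups, for instance those which come from $\mathrm{GL}_2$ over a real number field. They carry degenerate measures of positive entropy, to which our construction does not apply. So the following part of Simmons's question remains open.

\textbf{Question.} If $m+n$ is composite, can the dimension of $\Bad(c)$ jump between two values which are at most $\delta_0$?

We also do not treat unequal weights.

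\subsection{Structure of the paper}
Section \ref{S:leaf} introduces the leafwise measures, and Section \ref{S:est} proves two estimates for them. In Section \ref{S:slow} we deduce slow recurrence. Section \ref{S:chains} is devoted to the drift, and Section \ref{S:approx} to the construction of orbits which avoid the hole. In Section \ref{S:nondeg} we give the two criteria for nondegeneracy. Theorems \ref{T:DI} and \ref{T:Bad} are proved in Section \ref{S:cont}.

\section{Leafwise measures and dyadic partitions}\label{S:leaf}

\subsection{The space of lattices}
Let $d:=m+n$ and $G:=\SL_d(\R)$. Let $X:=G/\SL_d(\Z)$ be the space of unimodular lattices, with the metric induced by a right-invariant Riemannian metric on $G$. We write $|\cdot|$ for the Euclidean norm of vectors and matrices, and for the operator norm of bilinear forms. The letter $C$ denotes constants which may change from line to line. Set
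$$a_t:=\diag(2^{nt/d}I_m,2^{-mt/d}I_n),\qquad a:=a_1,$$
so that $au(\xi)a^{-1}=u(2\xi)$ and $as(\eta)a^{-1}=s(\eta/2)$. In the notation $a^t$, the time $t$ is an integer. For $\Lambda\in X$, let
$$\lambda(\Lambda):=\min_{0\neq(v_1,v_2)\in\Lambda}\max(\|v_1\|,\|v_2\|)^d,$$
where $v_1\in\R^m$ and $v_2\in\R^n$. Let $f_-(\Lambda)$ and $f_+(\Lambda)$ be the minimum and the maximum of $\lambda(a_t\Lambda)$ over $t\in[0,1]$. The functions $\log f_\pm$ are Lipschitz, and $\{f_-\geq c\}$ is compact for $c>0$. With $\Lambda_\alpha:=u(\alpha)\Z^d$, Dani's correspondence \cite{Da} reads
\begin{equation}\label{E:dani}
\Lag(\alpha)=\liminf_{t\to\infty}f_-(a^t\Lambda_\alpha),\qquad \Dir(\alpha)=\limsup_{t\to\infty}f_+(a^t\Lambda_\alpha).
\end{equation}
For $S\subset X$ we put
$$E(S):=\{\alpha:\ a^t\Lambda_\alpha\in S\text{ for all large }t\}.$$

\subsection{Leafwise measures}
By an \emph{ergodic measure} we mean an ergodic $a$-invariant probability measure $\mu$ on $X$. We set $\delta=\delta(\mu):=h_\mu(a)/\log2$.

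We use the following facts from \cite[Sections 6 and 7]{EL}. For almost every $\Lambda$ there is a Radon measure $\mu^u_\Lambda$ on $\fu$, defined up to a scalar, whose support contains $0$. Through the map $\xi\mapsto u(\xi)\Lambda$, its restrictions give the conditional measures of $\mu$ on the plaques of any flow box. On a set of full measure, $\mu^u_{u(\xi)\Lambda}$ is the translate of $\mu^u_\Lambda$ by $-\xi$, and $\mu^u_{a\Lambda}$ is its image under $\xi\mapsto2\xi$. Moreover,
\begin{equation}\label{E:dim}
\lim_{r\to0}\frac{\log\mu^u_\Lambda(B(0,r))}{\log r}=\delta.
\end{equation}
The measures $\mu^s_\Lambda$ on $\fs$ have the same properties, with $a^{-1}$ in place of $a$ and the same $\delta$.

\begin{lemma}\label{L:cone}
There is a linear subspace $V^u\subset\fu$ which, for almost every $\Lambda$, is the closed convex cone generated by $\supp\mu^u_\Lambda$.
\end{lemma}

\begin{proof}
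The cone is the same at $\Lambda$ and at $a\Lambda$, so it is almost everywhere equal to a fixed cone $V^u$. For almost every $\Lambda$ and $\mu^u_\Lambda$-almost every $\xi$, we have $-\xi\in\supp\mu^u_{u(\xi)\Lambda}\subset V^u$. Hence $-V^u\subset V^u$.
\end{proof}

The subspace $V^s\subset\fs$ is defined in the same way.

\begin{definition}
The measure $\mu$ is \emph{nondegenerate} if $V^u=\fu$ and $V^s=\fs$.
\end{definition}

\subsection{Dyadic partitions}
We place a random dyadic grid on each leaf, a device which is familiar from the theory of fractal distributions \cite{Ho}. Let $D:=mn$, and identify $\fu$ and $\fs$ with $\R^D$. Let $\Sigma:=(\{0,1\}^D)^{\Z}$, with the uniform Bernoulli measure, and write $[\omega]:=\sum_{i\geq1}2^{-i}\omega_i$. Let $\hX:=X\times\Sigma\times\Sigma$, with the product measure $\hm$. Let $T$ act by $a$ on the first factor, by the left shift on the second and by the right shift on the third. Then $T$ is ergodic. For $x=(\Lambda,\omega,\omega')$ we write
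$$x(t):=a^t\Lambda.$$

Let $\UU(x)$ be the set of points $(u([\tilde\omega]-[\omega])\Lambda,\tilde\omega,\omega')$ with $\tilde\omega_i=\omega_i$ for $i\leq0$. These sets form a measurable partition, and the coordinate $[\tilde\omega]$ identifies each atom with the unit cube $[0,1)^D$. Under this identification, the conditional measure of $\hm$ on $\UU(x)$ is the normalized restriction of $\mu^u_\Lambda$ to $[0,1)^D-[\omega]$, translated by $[\omega]$. Indeed, in a flow box with plaque coordinate $\xi$, the quantity $[\omega]-\xi$ modulo $\Z^D$ is constant on atoms, and it is uniformly distributed and independent of the lattice.

The partition $\cS$ is defined in the same way from $s$ and $\omega'$. Put $\UU_t:=T^{-t}\UU$ and $\cS_t:=T^{-t}\cS$. Their atoms are identified with the unit cube through $T^t$. For $i\geq0$, the atoms of $\UU_{t+i}$ inside an atom of $\UU_t$ are the dyadic cubes of level $i$, that is, of side $2^{-i}$. The same holds for $\cS_{t-i}$ inside $\cS_t$. By the Borel--Cantelli lemma, $\UU_N(x)$ contains the ball of radius $2^{-N}/N^2$ about $x$ for large $N$. So \eqref{E:dim} gives, almost everywhere,
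\begin{equation}\label{E:smb}
\hm(\UU_N(x)\mid\UU(x))=2^{-\delta N+o(N)}.
\end{equation}

\subsection{Spread measures}
Let $\sigma$ be a probability measure on the unit cube, and let $\theta>0$. We say that $\sigma$ is \emph{$\theta$-spread} if, for every convex set $K\subset\R^D$, the $\theta$-neighborhood of $\partial K$ has mass at most $1-\theta$. In particular this applies to hyperplanes. A point $\xi_0$ is \emph{$\theta$-central} if
$$\sigma\{\xi:\langle v,\xi-\xi_0\rangle\geq\theta\}\geq\theta\quad\text{for every unit vector }v.$$
Let $A^u$ be the set of $x\in\hX$ such that the conditional measure on $\UU(x)$ is $\theta$-spread and $x$ is $\theta$-central for it. Define $A^s$ similarly.

\begin{lemma}\label{L:spread}
If $\mu$ is nondegenerate, then $A^u$ and $A^s$ have measure greater than $0.99$ for all small $\theta$.
\end{lemma}

\begin{proof}
Consider the event that $x$ lies in the interior of the convex hull of the support of the conditional measure on $\UU_{-L}(x)$. Its probability does not depend on $L$, by invariance. It tends to $1$ as $L\to\infty$, by Lemma \ref{L:cone}, since the atoms exhaust the leaf. Hence almost every $x$ is $\theta'$-central for some $\theta'>0$.

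Let $K$ be convex. If $\dist(x,\partial K)>\theta'/2$, then the ball $B(x,\theta'/4)$, which has positive mass, is at distance at least $\theta'/4$ from $\partial K$. Otherwise, let $v$ be an outer normal of $K$ at a boundary point within $\theta'/2$ of $x$. Then $\{\langle v,\xi-x\rangle\geq\theta'\}$ has mass at least $\theta'$, and is at distance at least $\theta'/2$ from $K$. So almost every $x$ belongs to $A^u$ for all small $\theta$. The same proof works for $A^s$.
\end{proof}

\section{Two estimates for spread measures}\label{S:est}

Fix $\theta>0$. A dyadic cube is \emph{spread} for $\sigma$ if the restriction of $\sigma$ to it, normalized and rescaled to the unit cube, is $\theta$-spread. A point $\xi$ is \emph{$N$-regular} if the cube of level $i$ containing $\xi$ is spread for at least $9N/10$ of the levels $0\leq i<N$. In this section $\beta>0$ and $C$ depend only on $\theta$ and $D$.

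\begin{lemma}\label{L:convex}
For every convex set $K$, the $N$-regular points within $2^{-N}$ of $\partial K$ have mass at most $C2^{-\beta N}$.
\end{lemma}

\begin{proof}
Choose $L$ with $(\sqrt D+1)2^{-L}<\theta$. Call a cube \emph{near} if it contains a point within $2^{-N}$ of $\partial K$. In a spread cube of level $i\leq N-L$, the near subcubes of level $i+L$ carry at most a fraction $1-\theta$ of the mass.

Fix a residue class modulo $L$. By induction along this class, the points within $2^{-N}$ of $\partial K$ which have at least $b$ spread levels $i\leq N-L$ in the class have mass at most $(1-\theta)^b$. An $N$-regular point has at least $9N/(10L)-1$ such levels in one of the $L$ classes.
\end{proof}

The second estimate is a variant of the fractal uncertainty principle of Dyatlov and Jin \cite{DJ}.

\begin{lemma}\label{L:fup}
Let $\sigma,\sigma'$ be probability measures on the unit cube, and let $\Phi$ be a real bilinear form with $2^N\leq|\Phi|<2^{N+1}$. If $f\in L^2(\sigma)$ and $g\in L^2(\sigma')$ vanish outside the respective sets of $N$-regular points, then
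$$\Big|\iint e^{\ii\Phi(\xi,\eta)}f(\xi)g(\eta)\,d\sigma(\xi)\,d\sigma'(\eta)\Big|\leq C2^{-\beta N}\|f\|_2\|g\|_2.$$
\end{lemma}

\begin{proof}
Fix an integer $l$ with $D2^{1-l}\leq1$. Let $L$ be a large integer, to be chosen in terms of $\theta$ and $D$. We may assume that $N\geq2L$.

Call a residue class modulo $L$ \emph{bad} for a point if it contains more than $N/(4L)$ levels $i<N$ at which the cube of the point is not spread. An $N$-regular point has at most $2L/5$ bad classes. Splitting $f$ and $g$ into $2^L$ pieces each, we may assume that the set of bad classes is constant on $\{f\neq0\}$ and on $\{g\neq0\}$. Then there are $i_0,j_0\in[0,L)$, not bad for $f$ and $g$ respectively, and an integer $M\geq0$ such that $i_0+j_0+ML=N+l$.

Put $i_p:=i_0+pL$ and $j_q:=j_0+qL$. Write $\xi=\sum_{p\geq-1}\xi_p$, where $\xi_p$ collects the binary digits of $\xi$ in the positions $i_p<i\leq i_{p+1}$. Write $\eta=\sum_{q\geq-1}\eta_q$ in the same way, using the $j_q$. Split $\Phi(\xi,\eta)=\Phi_0+\Phi_1$, where
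$$\Phi_0:=\sum_{p+q\leq M}\Phi(\xi_p,\eta_q),\qquad\Phi_1:=\sum_{p+q>M}\Phi(\xi_p,\eta_q).$$
There are $M+h+3$ terms with $p+q=M+h$, each of size $O(2^{-hL})$. So $\Phi_1$ is a series of products $\varphi(\xi)\varphi'(\eta)$ with $\sum\|\varphi\|_\infty\|\varphi'\|_\infty\leq C_D(M+4)2^{-L}$, where $C_D$ depends only on $D$. Expanding the exponential, we may replace $\Phi$ by $\Phi_0$ at the cost of the factor
\begin{equation}\label{E:loss}
\exp\big(C_D(M+4)2^{-L}\big).
\end{equation}

The operator with kernel $e^{\ii\Phi_0}$ is the conditional expectation on $\eta_{\leq M+1}$, followed by one step for each $p=-1,\dots,M+1$. With $q=M-p$, step $p$ takes a function $F$ of $(\xi_{<p},\eta_{\leq q})$ to the function
$$\int e^{\ii\Phi(\xi_{-1}+\dots+\xi_p,\,\eta_q)}F\,d\sigma'(\eta_q\mid\eta_{<q})$$
of $(\xi_{\leq p},\eta_{<q})$. We use the $L^2$ norm of $\sigma\times\sigma'$ throughout. For fixed $(\xi_{<p},\eta_{<q})$, this step is an operator from functions of $\eta_q$ to functions of $\xi_p$. Its kernel is $e^{\ii\Phi(\xi_p,\eta_q)}$, up to a unimodular function of $\eta_q$. Comparing with the Schatten $4$-norm, the fourth power of its norm is at most
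$$\E\cos\Phi(\xi_p-\xi_p',\eta_q-\eta_q'),$$
where the four variables are independent and have the conditional laws.

Let $0\leq p\leq M$, and suppose that the cubes determined by $\xi_{<p}$ and $\eta_{<q}$ are both spread. After rescaling these cubes, the form has norm in $[2^{-l},2^{1-l})$, so the argument of the cosine has modulus at most $1$. Assume that $\sqrt D2^{-L}\leq\theta/4$. With probability at least $\theta$, the rescaled vector $\xi_p-\xi_p'$ has a component of size at least $\theta/2$ along the top singular direction of the form. It then defines a linear functional of norm at least $2^{-l}\theta/2$, and we argue in the same way with $\eta_q-\eta_q'$. So the argument of the cosine has modulus at least $2^{-l}\theta^2/4$ with probability at least $\theta^2$. Hence the step has norm at most some $\kappa\in(0,1)$, which depends on $\theta$ and $D$ but not on $L$.

Let $b(\xi)$ count the levels $i_0,\dots,i_M$ at which the cube of $\xi$ is not spread, and define $b'(\eta)$ likewise. Multiply each step $0\leq p\leq M$ by $\kappa$ once for each of its two cubes which is not spread. This shows that the kernel $\kappa^{b(\xi)+b'(\eta)}e^{\ii\Phi_0}$ has norm at most $\kappa^{M+1}$. Where $f$ and $g$ are nonzero, we have $b,b'\leq M/4+O(1)$. So the integral with phase $\Phi_0$ is at most $C\kappa^{M/2}\|f\|_2\|g\|_2$. It remains to choose $L$ with $\exp(C_D2^{-L})\leq\kappa^{-1/4}$ and to multiply by \eqref{E:loss}.
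\end{proof}

\section{Slow recurrence to the boundary}\label{S:slow}

In this section and the next two, $\mu$ is a nondegenerate ergodic measure and $\theta$ is fixed by Lemma \ref{L:spread}. Note that $x$ is $N$-regular in $\UU_t(x)$ if $T^{t+i}x\in A^u$ for at least $9N/10$ of the indices $0\leq i<N$. The same holds in $\cS_t(x)$, with the condition $T^{t-i}x\in A^s$.

\begin{definition}
Let $O\subset X$ be open, and let $\rho(\Lambda):=\min\{1,\dist(\Lambda,X\setminus O)\}$. We say that $\mu$ is \emph{slowly recurrent in $O$} if, for almost every $\Lambda$,
$$\lim_{t\to\pm\infty}\frac{\log\rho(a^t\Lambda)}{t}=0.$$
\end{definition}

By recurrence, this implies that $\mu(O)=1$.

\begin{proposition}\label{P:slow}
Let $c>0$. If $\mu$ is carried by $\{f_-\geq c\}$, then it is slowly recurrent in $\{f_->c\}$. If $\mu$ is carried by $\{f_+\leq c\}$, then it is slowly recurrent in $\{f_+<c\}$.
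\end{proposition}

\begin{proof}
Suppose that the orbit of $\Lambda$ lies in the given closed set, and that $\rho(\Lambda)$ is small. We claim that $\Lambda$ contains nonzero vectors $v,w$, of length at most a constant $R$, such that
\begin{equation}\label{E:tight}
\big|\,\|v_1\|^m\|w_2\|^n-c\,\big|\leq C\rho(\Lambda).
\end{equation}
In the first case, take for $v=w$ a vector which realizes $f_-(\Lambda)$. The product in \eqref{E:tight} is the infimum of $\max(\|v_1\|,\|v_2\|)^d$ along the orbit of $v$, so it lies between $c$ and $f_-(\Lambda)$.

In the second case, the function $\log_2\lambda(a_t\Lambda)$ is piecewise linear with slopes $n$ and $-m$, and it is at most $\log_2c$. Moving uphill from a time which realizes $f_+(\Lambda)$, we reach a local maximum in bounded time. Let $v$ and $w$ realize $\lambda$ just before and just after it. Then the product in \eqref{E:tight} is the value of $\lambda$ at this maximum, so it lies between $f_+(\Lambda)$ and $c$. Since $\log f_\pm$ are Lipschitz, the claim follows.

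Almost every orbit returns to a compact set with gaps $o(|t|)$, so the shortest vector of $x(t)$ has length $2^{-o(|t|)}$. It follows that all nonzero $w\in x(t)$ of length at most $R$ satisfy $|w_1|\geq2^{-o(|t|)}$. Indeed, if $|w_1|\leq2^{-i}$, then $|a^iw|\leq C2^{-mi/d}$.

Fix $0<\eps'<\eps/2$, and let $N:=\lfloor\eps|t|/2\rfloor$. Let $E_t$ be the set of $x$ such that:
\begin{itemize}
\item $x$ is $N$-regular in $\cS_t(x)$;
\item $x(t)$ has no nonzero vector shorter than $2^{-\eps'|t|}$;
\item $x(t)$ contains $v,w$ of length at most $R$, with $|w_1|\geq2^{-\eps'|t|}$, for which the left side of \eqref{E:tight} is at most $2^{-\eps|t|}$.
\end{itemize}
Consider an atom of $\cS_t$ which meets $E_t$. Its lattices at time $t$ have the form $s(\eta)\Lambda$ with $\eta$ bounded, and there are at most $C2^{2d\eps'|t|}$ relevant pairs $v,w\in\Lambda$. The matrix $s(\eta)$ leaves $v_1$ and $w_1$ unchanged, and replaces $w_2$ by $w_2+\eta w_1$. For a given pair and large $|t|$, the third condition forces $\|v_1\|\geq1/C$. It then places $\eta$ within $C2^{-(\eps-\eps')|t|}\leq2^{-N}$ of the boundary of the convex set
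$$\{\eta:\ \|v_1\|^m\|w_2+\eta w_1\|^n\leq c\}.$$
By Lemma \ref{L:convex}, $\hm(E_t)\leq C2^{2d\eps'|t|-\beta N}$, which is summable if $\eps'$ is small. Almost everywhere, the first two conditions and the bound on $|w_1|$ hold for all large $|t|$. So the Borel--Cantelli lemma gives $\rho(x(t))\geq2^{-\eps|t|}/C$ for all large $|t|$.
\end{proof}

\section{Chains and their drift}\label{S:chains}

\subsection{Cuts and offsets}
Let $Z\subset G$ be the group of block diagonal matrices, and let $\fz$ be its Lie algebra. The brackets $[\xi,\eta]$ span $\fz$. Hence, for $w\in\fz$,
\begin{equation}\label{E:span}
\text{the form }(\xi,\eta)\mapsto\langle w,[\xi,\eta]\rangle\text{ has norm comparable to }|w|.
\end{equation}
Let $P\subset G$ be the group of matrices $p=\left(\begin{smallmatrix}A&0\\B&A'\end{smallmatrix}\right)$, and put $z(p):=\diag(A,A')$.

A \emph{cut} from $x$ to $y$, of depth $k$ at time $t$, is a point $x'\in\cS_{t-k}(x)\cap\UU_{t+k}(y)$. It determines $\xi$ and $\eta$ such that
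$$x'(t)=s(\eta)x(t),\qquad y(t)=u(\xi)x'(t).$$
Here $2^k\xi$ and $2^k\eta$ are differences of points in the unit cube. The \emph{drift} of the cut is $[\xi,\eta]$.

A \emph{chain} starting at time $t_0$ is a sequence of points $x_0,x_1,\dots$, together with cuts from $x_{i-1}$ to $x_i$ of depth $k_i$ at times $t_i\geq t_{i-1}+4k_i$. Given $p_0\in P$, we define the \emph{offsets} $p_i\in P$ and the \emph{corrections} $\zeta_i\in\fu$ by
\begin{equation}\label{E:offset}
u(\xi_i)s(\eta_i)\cdot a^{t_i-t_{i-1}}p_{i-1}a^{t_{i-1}-t_i}=p_i\,u(\zeta_i).
\end{equation}
At a time $t$ between cuts $i$ and $i+1$, the offset is $p(t):=a^{t-t_i}p_ia^{t_i-t}$.

\begin{lemma}\label{L:shadow}
If $|p_0-I|+\sum_i2^{-k_i}$ is small enough, then the offsets are well defined, and the following hold.
\begin{enumerate}
\item For $i\geq1$, the correction $\zeta_i$ and the lower left block of $p_i$ are $O(2^{-k_i})$, and
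$$z(p_i)=\big(I+[\xi_i,\eta_i]+O(16^{-k_i})\big)z(p_{i-1}).$$
\item Replacing $p_0$ by $p_0z$, with $z\in Z$, replaces every $p_i$ by $p_iz$.
\item Suppose that the chain is finite and $x_0(t_0)=p_0\Lambda$. Put $\zeta:=\sum_{i\geq1}2^{t_0-t_i}\zeta_i$. Then, from time $t_i$ until the next cut,
$$x_i(t)=p(t)\,u\Big(-\sum_{j>i}2^{t-t_j}\zeta_j\Big)\,a^{t-t_0}u(\zeta)\Lambda.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A,B,A'$ be the blocks of the offset just before cut $i$, so that $B=O(16^{-k_i})$. Solving \eqref{E:offset}, the blocks of $p_i$ and the correction are
\begin{equation}\label{E:blocks}
\begin{gathered}
A_i=(I+\xi_i\eta_i)A+\xi_iB,\qquad B_i=\eta_iA+B,\\
\zeta_i=A_i^{-1}\xi_iA',\qquad A_i'=A'-B_i\zeta_i.
\end{gathered}
\end{equation}
This gives (1) by induction. Statement (2) holds because $Z$ commutes with $a$ and normalizes $u(\fu)$. Finally, \eqref{E:offset} gives by induction $x_i(t)=p(t)a^{t-t_0}u(\sum_{1\leq j\leq i}2^{t_0-t_j}\zeta_j)\Lambda$, which is (3).
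\end{proof}

\subsection{The smoothness of the total drift}
Fix an integer $\ell\geq4(3d^2+2)/\beta$, with $\beta$ as in Lemma \ref{L:fup}. From now on constants may depend on $\ell$, but not on the large integer $k$. Put
$$k_1:=k,\qquad k_{j+1}:=\lfloor3k_j/2\rfloor,\qquad r_j:=4^{-k_j},\qquad r:=r_1,$$
$$\tau_0:=0,\qquad\tau_j:=\tau_{j-1}+4(\ell+1)k_j.$$
Note that $\tau_{j+1}\leq Ck_j$. A \emph{standard chain} starts at time $0$ and has infinitely many stages. Stage $j$ consists of $\ell$ cuts of depth $k_j$, at the times $\tau_{j-1}+4ik_j$ with $1\leq i\leq\ell$.

For the initial offset $p_0=s(\eta_0)$ with $|\eta_0|\leq1$, the offset just before the first cut is $I+O(r^2)$, so Lemma \ref{L:shadow} applies. It shows that $z(p_i)$ converges to some $z_\infty=I+O(r)$. We use the chart $\psi$ near the identity of $Z$ which sends $\diag(A,A')$ to the orthogonal projection of $\diag(A-I,I-A'^{-1})$ to $\fz$. Its derivative at the identity is the identity.

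\begin{proposition}\label{P:smooth}
Let $Y\subset\hX$ have measure at least $0.9$. There are $b,C_0>0$ such that, for all large $k$, every $y$ in a subset of $Y$ of measure at least $1/4$ has the following property. There is $w\in\fz$, with $|w|\leq C_0$, such that for every $|\eta_0|\leq1$ the closure of the set
$$\{r^{-1}\psi(z_\infty):\ \text{standard chains with $x_0=y$ and all $x_i\in Y$}\}$$
contains the ball $B(w,b)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a random chain.} We claim that there is $N_*$ such that, for all large $k$, some set $Y'\subset Y$ of measure at least $1/2$ has the following property. If $t$ is the time of a cut in stage $j$, then every $x\in Y'$ is $N$-regular in $\UU_{t+k_j}(x)$ and in $\cS_{t-k_j}(x)$ whenever
\begin{equation}\label{E:range}
N_*\leq N\leq3k\quad(j=1),\qquad k_j/2\leq N\leq3k_j\quad(j\geq2).
\end{equation}
For $j=1$ these are $2\ell$ conditions. By invariance and the ergodic theorem, each fails on a set of small measure if $N_*$ is large, uniformly in $k$. For $j\geq2$, use Egorov's theorem to restrict to a set on which the Birkhoff averages of $1_{A^u}$ and $1_{A^s}$ converge uniformly. The conditions concern subintervals of $[0,\tau_j]$ of length at least $\tau_j/C$, so they hold on this set for large $k$. This proves the claim.

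Let $\nu$ be the normalized restriction of $\hm$ to $Y'$. Choose $x_0$ with law $\nu$. If cut number $i$ has depth $k_j$ and time $t$, choose $x_i'$ from the conditional measure of $\nu$ on $\cS_{t-k_j}(x_{i-1})$. Then choose $x_i$ from the conditional measure of $\nu$ on $\UU_{t+k_j}(x_i')$. This gives a random standard chain, in which every point has law $\nu$.

We \emph{kill} the chain at cut $i$ if $Y'$ has conditional $\hm$-measure less than $(10i)^{-2}$ in one of these two atoms. The probability of being killed at some cut is at most $4\sum(10i)^{-2}<0.07$. For $\Xi\in\fz$, set
$$\mathcal F(x_0,\eta_0,\Xi):=\E\big[1_{\text{never killed}}\ e^{\ii\langle\Xi,\psi(z_\infty)\rangle}\mid x_0\big].$$
We will prove that, for $R:=|\Xi|\geq1/r$,
\begin{equation}\label{E:decay}
\int\sup_{|\eta_0|\leq1}|\mathcal F(x_0,\eta_0,\Xi)|\,d\nu(x_0)\leq C(Rr)^{-d^2-1}.
\end{equation}
Let $j$ be the least index with $R\leq r_j^{-2}$. If $j\geq2$, then $R>r_{j-1}^{-2}\geq r_j^{-4/3}$, so
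\begin{equation}\label{E:Rj}
Rr_j\geq R^{1/4}\geq2^{2k_j/3}.
\end{equation}

\emph{Step 2: separation of variables.} By \eqref{E:offset}, a cut multiplies the first $m$ columns of the offset on the left by $u(\xi)s(\eta)$. Waiting for $4k_j$ units of time multiplies them by $\diag(I,r_j^2I)$. Hence the upper block of $z_\infty$ is a product $M_+M_0M_-$. Here $M_-$ is a $d\times m$ matrix which depends on $\eta_0$ and on the stages before $j$, and $M_+$ is an $m\times d$ matrix which depends on the stages after $j$. Both are bounded. The upper block of $M_-$ and the left block of $M_+$ are $I+O(r)$. The middle factor is
$$M_0=\diag\Big(I+\sum\xi_i\eta_i,\ 0\Big)+r_j^2\,\Pi,$$
where the sum is over the cuts of stage $j$. The entries of $\Pi$ are polynomials, of bounded degree and with bounded coefficients, in the entries of the $2^{k_j}\xi_i$ and $2^{k_j}\eta_i$.

Similarly, the last $n$ rows of the inverse of the offset are multiplied on the right by $s(-\eta)u(-\xi)$ and by $\diag(r_j^2I,I)$. So the inverse of the lower block of $z_\infty$ is a product $M_-'M_0'M_+'$ of the same kind, where the main term of $M_0'$ is $\diag(0,I+\sum\eta_i\xi_i)$.

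Each of the four matrices $M_\pm,M'_\pm$ has a square block equal to $I+O(r)$. Round these four blocks to a grid of mesh $1/R$. This splits the expectation into at most $C(Rr)^{2d^2}$ parts. Each part is defined by a condition on $\eta_0$ and the earlier stages, and a condition on the later stages. On each part,
$$\langle\Xi,\psi(z_\infty)\rangle=\text{const}+\sum\Phi(\xi_i,\eta_i)+\Psi.$$
The bilinear form $\Phi$ depends only on $\Xi$ and the rounded blocks. It differs from $\langle\Xi,[\xi,\eta]\rangle$ by a form of norm $O(Rr)$, so $|\Phi|$ is comparable to $R$ by \eqref{E:span}. Since $Rr_j^2\leq1$, the remainder $\Psi$ is a polynomial of bounded degree, with bounded coefficients, in bounded variables. These variables are the entries of $M_\pm$, $M_\pm'$, $2^{k_j}\xi_i$ and $2^{k_j}\eta_i$, and the rounding errors multiplied by $R$.

Expand $e^{\ii\Psi}$ into monomials. Each part becomes a series, whose coefficients have bounded absolute sum and do not depend on $\eta_0$, of terms
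\begin{equation}\label{E:term}
\E\Big[g_-\cdot\prod_i\Big(1_{\text{not killed at }i}\ \varphi_i(\xi_i)\varphi_i'(\eta_i)e^{\ii\Phi(\xi_i,\eta_i)}\Big)\cdot g_+\ \Big|\ x_0\Big].
\end{equation}
The product is over the cuts of stage $j$. The function $g_-$ depends on $\eta_0$ and the earlier stages, and $g_+$ depends on the later stages. All the factors have modulus at most $1$.

\emph{Step 3: the gain at one cut.} For a cut $i$ of stage $j$, define an operator on $L^2(\nu)$ by
$$(\mathcal K_if)(x):=\E\big[1_{\text{not killed at }i}\ \varphi_i(\xi_i)\varphi_i'(\eta_i)e^{\ii\Phi(\xi_i,\eta_i)}f(x_i)\mid x_{i-1}=x\big].$$
To bound $\int g\,\mathcal K_if\,d\nu$, condition on $x_i'$. Then $x_{i-1}$ and $x_i$ are independent, and their laws are the conditional measures of $\nu$ on the two atoms through $x_i'$. In the coordinates of the two unit cubes, the phase is $-r_j\Phi$, up to functions of a single variable.

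Let $2^N\leq r_j|\Phi|<2^{N+1}$. Since $R\leq r_j^{-2}$, and by \eqref{E:Rj}, the integer $N$ lies in the range \eqref{E:range}, unless $j=1$ and $Rr$ is bounded. In that case we use the trivial bound $\|\mathcal K_i\|\leq1$. Otherwise we apply Lemma \ref{L:fup} to the conditional measures of $\hm$ on the two atoms, with functions which vanish outside $Y'$. Passing to the conditional measures of $\nu$ costs a factor of at most $(10i)^2$, since the chain is not killed. Integrating over $x_i'$ and using the Cauchy--Schwarz inequality, we get in all cases
$$\|\mathcal K_i\|\leq Cj^2(Rr_j)^{-\beta}.$$

Put $i_0:=(j-1)\ell$, and let $\tilde g_+$ be the conditional expectation of $g_+$ given $x_{i_0+\ell}$. By the Markov property, the modulus of \eqref{E:term} is at most
$$\E\big[\,|\mathcal K_{i_0+1}\cdots\mathcal K_{i_0+\ell}\,\tilde g_+|(x_{i_0})\mid x_0\big].$$
This bound does not involve $\eta_0$, and its integral is at most $\prod\|\mathcal K_i\|$. Hence the left side of \eqref{E:decay} is at most
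$$C(Rr)^{2d^2}j^{2\ell}(Rr_j)^{-\beta\ell}.$$
If $j\geq2$, then \eqref{E:Rj} gives $Rr_j\geq(Rr)^{1/4}$ and $j^{2\ell}\leq CRr$. So \eqref{E:decay} follows from the choice of $\ell$.

\emph{Step 4: conclusion.} Since $\dim\fz<d^2$, the estimate \eqref{E:decay}, Markov's inequality and Fourier inversion give a set of points $x_0$, of $\nu$-measure at least $1/2$, with two properties. First, the chain from $x_0$ survives with probability at least $1/2$. Second, for every $\eta_0$, the law of $r^{-1}\psi(z_\infty)$ on the event of survival has a $C$-Lipschitz density.

This law is carried by a ball $B(0,C_0)$. So for $\eta_0=0$ the density is bounded below by a positive constant on some ball $B(w,b)$, with $b$ independent of $k$ and $x_0$. By the linear recursions of Step 2, changing $\eta_0$ moves $z_\infty$ by $O(r^2)$, and so it moves $r^{-1}\psi(z_\infty)$ by $O(r)$. As the densities are $C$-Lipschitz, they change uniformly by $o(1)$ as $k\to\infty$. Hence they are all positive on $B(w,b)$.
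\end{proof}

\subsection{Steering the drift}
The ball in Proposition \ref{P:smooth} need not contain the origin. We correct this by a bounded number of earlier cuts.

\begin{proposition}\label{P:steer}
Given $b,C_0>0$, there are positive integers $e,q$ with the following property. Let $Y_k\subset\hX$ be sets with $\hm(Y_k)\to1$ as $k\to\infty$. Then, for all $y$ outside a set of measure $o(1)$ and all $w\in\fz$ with $|w|\leq C_0$, there is a chain such that:
\begin{enumerate}
\item it starts at time $-10(q+1)k$, and has at most $q$ cuts, all of depth $k+e$ and at negative times;
\item all its points $x_i$ lie in $Y_k$, and the last one is $y$;
\item $\big|w+r^{-1}\sum[\xi_i,\eta_i]\big|\leq b/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $k':=k+e$. By \eqref{E:span}, there is $c_1>0$ such that the form $\langle w,[\xi,\eta]\rangle$ has norm at least $c_1|w|$. We say that a cut of depth $k'$ \emph{reduces} $w$ if
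$$\langle w,[\xi,\eta]\rangle\leq-c_1\theta^24^{-k'}|w|.$$
In this case, adding $r^{-1}[\xi,\eta]$ to $w$ decreases $|w|^2$ by at least $2c_1\theta^24^{-e}|w|-C16^{-e}$. Choose $e$ so that this is at least a positive constant whenever $|w|>b/2$. Then there is $q$ such that at most $q$ reductions bring any $w$ with $|w|\leq C_0$ into the ball of radius $b/2$.

\textbf{Claim.} Let $i\geq1$, and let $Y'_k$ be sets whose measure tends to $1$. For $y$ outside a set of measure $o(1)$, there is a time $t\in[-10ik,-10ik+k]$ at which, for every $w$, some cut from a point of $Y_k'$ to $y$ reduces $w$.

The proposition follows by applying the claim for $i=q,q-1,\dots,1$. We start from $Y'_k=Y_k$, and at each step we take for the next $Y'_k$ the intersection of $Y_k$ with the set of points $y$ just obtained. The chain is then built backwards from its last point.

To prove the claim, fix $L$ and consider the first $L$ times of the interval. By invariance and the ergodic theorem, one of them satisfies
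\begin{equation}\label{E:both}
T^{t+k'}y\in A^u\quad\text{and}\quad T^{t-k'}y\in A^s,
\end{equation}
unless $y$ lies in a set whose measure tends to $0$ as $L\to\infty$, uniformly in $k$.

For each of these $L$ times, choose $x'$ from the conditional measure of $\hm$ on $\UU_{t+k'}(y)$, and then $x$ from the conditional measure on $\cS_{t-k'}(x')$. Call the outcome \emph{bad} if $x\notin Y_k'$, or if exactly one of $T^{t-k'}x'$ and $T^{t-k'}y$ lies in $A^s$. If $y$ has law $\hm$, a bad outcome has probability $o(1)$. Indeed, $x$ has law $\hm$, and the two other points are independent samples from a common atom of $\UU_{2k'}$, so the martingale convergence theorem applies. By Markov's inequality, for $y$ outside a set of measure $o(1)$, the conditional probability of a bad outcome is less than $\theta^2/2$ at each of the $L$ times.

Now let $t$ satisfy \eqref{E:both}, and fix $w$. Since $y$ is central in its atom, with probability at least $\theta$ the vector $2^{k'}\xi$ has component at least $\theta$ along the top singular direction of the form. Given such an $x'$ with $T^{t-k'}x'\in A^s$, the cut reduces $w$ with probability at least $\theta$, since $x'$ is central. So the cut reduces $w$ with probability greater than $\theta^2/2$, and one such outcome is not bad. Letting $k\to\infty$ and then $L\to\infty$ proves the claim.
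\end{proof}

\section{The approximation of nondegenerate measures}\label{S:approx}

\begin{theorem}\label{T:approx}
Let $\mu$ be a nondegenerate ergodic measure which is slowly recurrent in an open set $O$. Then
$$\sup\{\dim_HE(K):\ K\subset O\text{ compact}\}\geq\delta(\mu).$$
\end{theorem}

\begin{proof}
Fix $\eps\in(0,1)$. We will find an open set $\Omega$ such that every unstable plaque through $\Omega$ returns to $\Omega$ in many ways, while staying in a compact subset of $O$.

\emph{Step 1: typical points.} By slow recurrence, the sets
$$X_k:=\{\Lambda:\ \rho(a^{-t}\Lambda)\geq2^{-k/2-t}\text{ for all }t\geq0\}$$
satisfy $\mu(X_k)\to1$. Fix a countable base of the topology of $X$. By Egorov's theorem there is $Y_0\subset\hX$, of measure at least $0.95$, such that the lattices $x(0)$ with $x\in Y_0$ lie in a compact set, and each of the following holds uniformly on $Y_0$:
\begin{enumerate}
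\item[(a)] $\min_{0\leq t\leq N}\rho(x(t))\geq2^{-o(N)}$;
\item[(b)] the estimate \eqref{E:smb};
\item[(c)] for each basic open set $\Omega'$ and each $k$, the convergence of the frequency of visits of $x(t)$ to $\Omega'\cap X_k$.
\end{enumerate}
By martingale convergence there is $Y\subset Y_0$, of measure at least $0.9$, on which $\hm(Y_0\mid\UU_N(x))\geq1/2$ for all $N$ beyond a fixed bound.

\emph{Step 2: the set $\Omega$.} Take $b,C_0$ from Proposition \ref{P:smooth} for this $Y$, and take $e,q$ from Proposition \ref{P:steer}. Put $t_0:=-10(q+1)k$. Let $Y_k$ be the set of $x$ such that
$$\rho(x(t))\geq2^{-k/2}\text{ for }t_0\leq t\leq0,\qquad x(t_0)\in\supp(\mu|_{X_k}).$$
Then $\hm(Y_k)\to1$. Fix a large $k$ and a point $y$ to which both propositions apply. Let $w$ be given by the first, and let $x_*$ be the first point of the chain given by the second for this $w$. Define
$$\Omega:=\{\Lambda:\ x_*(t_0)=p_0u(\zeta_0)\Lambda\text{ with }p_0\in P,\ |p_0-I|<r^2,\ |\zeta_0|<r^2\}.$$
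This is an open neighborhood of $x_*(t_0)$. Choose a basic neighborhood $\Omega'$ of $x_*(t_0)$ with compact closure in $\Omega$. Then $\mu(\Omega'\cap X_k)>0$.

\emph{Step 3: returning to $\Omega$.} Let $J$ be large in terms of all the previous choices. Put $M:=\tau_J+k_J$ and $N:=\lceil M/\eps\rceil$.

Let $\Lambda\in\Omega$, with $p_0$ and $\zeta_0$ as above. Follow the chain from $x_*$ to $y$ with initial offset $p_0$. By Lemma \ref{L:shadow}, the offset at time $0$ has the form $s(\eta_0)z$, with $|\eta_0|\leq1$ and $z=I+\sum[\xi_i,\eta_i]+O(r^2)$. Therefore $r^{-1}\psi(z^{-1})\in B(w,b)$. By Proposition \ref{P:smooth}, there is a standard chain in $Y$, starting from $y$, such that
\begin{equation}\label{E:cancel}
|z_\infty z-I|\leq r_J.
\end{equation}
We follow its first $J$ stages, and arrive at a point $x\in Y$.

By (b) and the definition of $Y$, the atom $\UU_M(x)$ contains $2^{\delta(N-M)-o(N)}$ points $y'\in Y_0$ which lie in pairwise non-adjacent atoms of $\UU_N$. For each of them, end the chain with the cut from $x$ to $y'$ of depth $k_J$ at time $\tau_J$, for which $x'=x$ and $\eta=0$. By (c), there is a time $t_*\in[N,(1+\eps)N]$ with $y'(t_*)\in\Omega'\cap X_k$. Put
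$$\zeta=\zeta(y'):=\zeta_0+\sum_{i\geq1}2^{t_0-t_i}\zeta_i,\qquad r_*:=2^{-2k/3}.$$
We claim the following, where $C$ does not depend on $k$ or $J$.
\begin{enumerate}
\item[(i)] We have $|\zeta|\leq C2^{-k}$, and distinct points $y'$ give values of $\zeta$ at distance at least $2^{t_0-N}/C$.
\item[(ii)] The lattice $a^{t_*-t_0}u(\zeta)\Lambda$ belongs to $\Omega$.
\item[(iii)] There is a compact set $K\subset O$, independent of $\Lambda$ and $y'$, which contains $a^{t-t_0}u(\zeta')\Lambda$ whenever $t_0\leq t\leq t_*$ and $|\zeta'-\zeta|\leq r_*2^{t_0-t_*}$.
\end{enumerate}

The bound on $|\zeta|$ follows from Lemma \ref{L:shadow}(1). Only the last correction depends on $y'$. By \eqref{E:blocks} it equals $(A+\xi B)^{-1}\xi A'$, which is a uniformly bi-Lipschitz function of $\xi$. The values of $\xi$ are $2^{\tau_J-N}$-separated. This proves (i).

Next we compare $a^{t-t_0}u(\zeta)\Lambda$ with the lattice $x_i(t)$ of the chain, using Lemma \ref{L:shadow}(3). Up to the first cut of stage $1$, their distance is at most $C2^{-k}$, while $\rho(x_i(t))\geq2^{-k/2}$. After a cut of stage $j$, the remaining drift is $O(r_j)$. So, by \eqref{E:cancel} and Lemma \ref{L:shadow}(2), the offset is $I+O(2^{-k_j})$. Hence the distance is at most $C2^{-k_j}$ until the next cut. During this time $\rho(x_i(t))\geq2^{-k_j/2}$, by (a), since $\tau_{j+1}\leq Ck_j$ and $k$ is large. After the last cut, the distance is at most $C2^{-k_J}$. Also $\rho(y'(t))\geq2^{-k_J/2}$ up to time $t_*$, since $t_*\leq Ck_J/\eps$ and $J$ is large. In particular, (ii) holds.

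Replacing $\zeta$ by $\zeta'$ moves the lattice at time $t$ by at most $Cr_*2^{t-t_*}$. Before the last cut this is at most $C2^{-k_J}$. After the last cut it is at most $C2^{-k/6}\rho(y'(t))$, because $y'(t_*)\in X_k$. So at all times $a^{t-t_0}u(\zeta')\Lambda$ is within $\rho(x_i(t))/2$ of $x_i(t)$. The lattices $x_i(t)$ lie in a fixed compact set and satisfy $\rho\geq2^{-k_J/2}$. This proves (iii).

\emph{Step 4: a Cantor set.} By (i), the closed balls $B(\zeta,r_*2^{t_0-t_*})$ lie in $B(0,r_*)$, and their mutual distances are at least $2^{t_0-N}/(2C)$. The map $a^{t_*-t_0}$ takes the corresponding piece of the unstable leaf of $\Lambda$ to the ball of radius $r_*$ about a point of $\Omega$. So we can repeat Step 3 inside each ball, and continue indefinitely.

We obtain a Cantor set of matrices $\zeta$ such that the forward orbit of $u(\zeta)\Lambda$ stays in $K$. Each ball has at least $2^{\delta(N-M)-o(N)}$ children. Their relative gaps are bounded below, and their relative radii are at least $2^{t_0-(1+\eps)N}$. By the mass distribution principle, the Hausdorff dimension is at least
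$$\frac{\delta(N-M)-o(N)}{(1+\eps)N+|t_0|},$$
which tends to $\delta(1-\eps)/(1+\eps)$ as $J\to\infty$.

Finally, expanding horospheres are equidistributed \cite{KM}, so there are $\alpha_0$ and $t$ with $a^t\Lambda_{\alpha_0}\in\Omega$. Take this lattice as $\Lambda$. Then $\alpha_0+2^{-t}\zeta\in E(K)$ for every $\zeta$ in the Cantor set.
\end{proof}

\section{The nondegeneracy of ergodic measures}\label{S:nondeg}

Passing to the dual lattice conjugates $a$ to $a^{-1}$ and $s(\eta)$ to $u(-\eta^{T})$. It preserves ergodicity, entropy and compactness of the support. So in the criteria below it is enough to prove that $V^u=\fu$.

\subsection{Degenerate measures and proper subgroups}
We first recall a standard covering estimate, whose proof follows Ma\~n\'e \cite{Ma}. Let
$$B_N:=\{g\in G:\ |a^tga^{-t}-I|\leq1/2\text{ for }0\leq t\leq N\}.$$

\begin{lemma}\label{L:bowen}
Let $\mu$ be ergodic and $\eps>0$. For all large $N$, a set of measure at least $1-\eps$ is covered by $2^{(\delta+\eps)N}$ sets of the form $B_N\Lambda$.
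\end{lemma}

\begin{proof}
Let $Q$ be compact with $\mu(Q)>1-\eps/2$, and let $\eps_0$ be much smaller than the injectivity radius on $Q$. Divide the set of points of $Q$ with return time $j$ into at most $C^j$ cells of diameter at most $\eps_02^{-j}$. Together with $X\setminus Q$, they form a partition, which has finite entropy by Kac's formula.

Suppose that $\Lambda$ and $g\Lambda$ lie in $Q$, with $g$ near the identity, and have the same itinerary up to time $N$. Conjugation by $a$ at most doubles $|g-I|$. So, by induction on the visits to $Q$, the element $a^tga^{-t}$ stays within the injectivity radius, and $g\in B_N$. The Shannon--McMillan--Breiman theorem now gives the result.
\end{proof}

\begin{lemma}\label{L:trap}
Let $\mu$ be ergodic, with $V^u\neq\fu$. Then there is a proper closed connected subgroup $H\subset G$, which contains all $a_t$ and $u(V^u)$, with the following properties.
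\begin{enumerate}
\item There is a compact set $Q\subset X$ such that, for every $\eps>0$ and all large $N$, a subset of $Q$ of measure at least $0.99$ is the union of $2^{\eps N}$ \emph{pieces}. Any two lattices in the same piece differ by some $h\in G$ with $|h-I|\leq\eps$ and $\dist(h,H)\leq2^{-N}$.
\item The Lie algebra $\fh$ of $H$ satisfies $\dim(\fh\cap\fu)\geq\delta$ and $\dim(\fh\cap\fs)\geq\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_0\in\bigwedge^n\R^d$ be the wedge of the last $n$ basis vectors. Let $W(\Lambda)$ be the span of the vectors $u(-\xi)e_0$ with $\xi\in\supp\mu^u_\Lambda$. Then $W(a\Lambda)=aW(\Lambda)$. Every orbit of $a$ in a Grassmannian converges. So, by recurrence and ergodicity, $W(\Lambda)$ is almost everywhere equal to a fixed subspace $W$, which is invariant under all $a_t$.

The entries of $\xi$ are, up to sign, coordinates of $u(-\xi)e_0$. As $V^u\neq\fu$, the subspace $W$ is proper. Its stabilizer is therefore a proper algebraic subgroup of $G$, and we let $H$ be its identity component. We have $W(u(\xi)\Lambda)=u(\xi)W(\Lambda)$ for typical $\xi$, so the stabilizer contains $u(\xi)$ for all $\xi\in\supp\mu^u_\Lambda$. Algebraic subgroups of $\fu$ are linear subspaces, so $u(V^u)\subset H$.

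(1) Choose lifts $g_\Lambda\in G$, in a bounded set, of the lattices in a compact set $Q$ of measure greater than $0.999$. We will show that the subspaces $g_\Lambda^{-1}W$ take few values at precision $2^{-N}$.

For $g\in G$, let $\pi(g)$ be the line spanned by $g^{-1}e_0$. For bounded $g$, the map $\xi\mapsto\pi(u(\xi)g)$ is bi-Lipschitz on bounded sets, and it sends $V^u$ to lines in $g^{-1}W$. If $h\in B_N$, then the upper right block of $h^{-1}$ is $O(2^{-N})$, so $\pi(hg)$ is within $C2^{-N}$ of $\pi(g)$.

Let $q:=\dim W$. By the invariance argument in the proof of Lemma \ref{L:spread}, $W$ is already spanned by the vectors $u(-\xi)e_0$ which come from the support of the conditional measure on $\UU(x)$. So there is $\theta_1>0$ such that, for $x$ outside a set of measure $0.001$, the displacements $\xi_1,\dots,\xi_q$ of $q$ independent samples from $\UU(x)$ satisfy
\begin{equation}\label{E:indep}
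|u(-\xi_1)e_0\wedge\dots\wedge u(-\xi_q)e_0|\geq\theta_1
\end{equation}
with probability at least $\theta_1$. Here the wedge is taken in $\bigwedge^qW$.

Let $\eps'>0$ be small in terms of $\eps$ and $\theta_1$. Call $y\in\hX$ \emph{good} if $y(0)$ lies in the set given by Lemma \ref{L:bowen} for $\eps'$, and the ball of radius $2^{-N}$ about $y$ in $\UU(y)$ has mass at most $2^{-(\delta-\eps')N}$. For large $N$ and for $x$ outside another set of measure $0.001$, with probability at least $\theta_1/2$ the samples satisfy \eqref{E:indep} and are all good.

Now let $\Lambda=x(0)\in Q$, with $x$ outside the two exceptional sets. The lines $\pi(u(\xi)g_\Lambda)$ which come from good samples lie in a family of at most $C2^{(\delta+\eps')N}$ balls of radius $2^{-N}$, and this family does not depend on $x$. Each ball accounts for good samples of mass at most $C2^{-(\delta-\eps')N}$. So at least $2^{q(\delta-\eps')N}/C$ different $q$-tuples of balls arise from samples satisfying \eqref{E:indep}. Each such tuple determines $g_\Lambda^{-1}W$ up to an error $C2^{-N}$. Since there are at most $C2^{q(\delta+\eps')N}$ tuples in all, the subspaces $g_\Lambda^{-1}W$ are covered by $C2^{2q\eps'N}$ balls of radius $C2^{-N}$.

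Subdivide these balls, and the bounded set of lifts, into a bounded number of smaller sets. If $\Lambda,\Lambda'$ lie in the same class, then $h=g_{\Lambda'}g_\Lambda^{-1}$ is near the identity and moves $W$ by a small multiple of $2^{-N}$. The orbit map $G/H\to GW$ is an immersion, so $\dist(h,H)\leq2^{-N}$.

(2) By (1) and \eqref{E:dim}, for large $N$ some atom of $\cS$ contains at least $2^{(\delta-2\eps)N}$ points which are $2^{-N}$-separated, have mutual distances at most $\eps$, and whose lattices lie in one piece. Let $\eta$ be the difference of two of them. If $\eps$ is small compared with the injectivity radius on $Q$, then the corresponding element $h$ equals $s(\eta)$. Hence $\eta$ is within $C2^{-N}$ of $\fh\cap\fs$. It follows that $\delta-2\eps\leq\dim(\fh\cap\fs)$. The same argument applies to $\fu$.
\end{proof}

We will use two facts about a proper Lie subalgebra of $\mathfrak{sl}_d(\C)$ which acts irreducibly on $\C^d$. Both are in \cite[Theorems 1.4 and 1.6]{Kz}.
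\begin{enumerate}
\item[(I)] If it is normalized by a unipotent matrix $g$ with $g-I$ of rank one, then it is a symplectic algebra $\mathfrak{sp}_d$.
\item[(II)] (Gabber) If $d$ is prime, then it is $\mathfrak{so}_d$, or $\mathfrak{sl}_2$ acting by a symmetric power, or $\mathfrak g_2$ with $d=7$.
\end{enumerate}
In all these cases the algebra preserves a nondegenerate bilinear form, so the spectrum of each of its elements is symmetric about $0$. If it contains $\log a$, this forces $m=n$.

\subsection{Measures of large entropy}

\begin{proposition}\label{P:large}
Every ergodic measure with $\delta(\mu)>\delta_0$ is nondegenerate.
\end{proposition}

\begin{proof}
Otherwise, Lemma \ref{L:trap} gives a proper subalgebra $\fh$, containing $\log a$, such that $\fh\cap\fu$ and $\fh\cap\fs$ both have codimension less than $mn/d$. Note that $mn/d<\min(m,n)$ and $mn/d\leq d/4$. We complexify.

Suppose that $\fh$ preserves a proper nonzero subspace. This subspace is $a$-invariant, so it is the sum of a subspace of $\C^m$ of dimension $i$ and a subspace of $\C^n$ of dimension $j$. The two codimensions are then at least $j(m-i)$ and $i(n-j)$. If $i\in\{0,m\}$ or $j\in\{0,n\}$, one of these numbers is at least $\min(m,n)$. Otherwise $d\geq4$, and their sum is at least
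$$(j+m-i-1)+(i+n-j-1)=d-2\geq d/2.$$
Both cases are impossible.

So $\fh$ acts irreducibly. Since its codimension in $\fu$ is less than $m$, the space $\fh\cap\fu$ contains a matrix with exactly one nonzero column. By (I), $\fh$ is symplectic, and $m=n\geq2$. Then $\fh\cap\fu$ is a copy of the space of symmetric matrices, and its codimension is $m(m-1)/2\geq m/2=mn/d$. This is again a contradiction.
\end{proof}

\subsection{Measures in prime dimension}

\begin{proposition}\label{P:prime}
If $d$ is prime, then every compactly supported ergodic measure of positive entropy is nondegenerate.
\end{proposition}

\begin{proof}
Suppose that $V^u\neq\fu$, and let $H$ be given by Lemma \ref{L:trap}. Since $d$ is odd, we have $m\neq n$, so by (II) the group $H$ acts reducibly on $\C^d$. A real irreducible representation of odd dimension stays irreducible over $\C$. Hence $H$ preserves a proper nonzero subspace $W'\subset\R^d$. For a matrix $g$, let $\Delta(g)$ be the norm of the induced map $W'\to W'^\perp$. Both subspaces are $a$-invariant, so conjugation by $a^t$ multiplies $|g|$ and $\Delta(g)$ by at most $2^{|t|}$.

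\emph{Step 1: an algebra of returns.} Let $\Lambda\in\supp\mu$. Call a matrix \emph{integral} if it maps $\Lambda$ into itself. By compactness, $\Lambda$ has a bounded basis, in which these are the integer matrices. Let $M$ be a large multiple of $4$, let $L:=100d^2$, and let $N:=M^{L+1}N_0$, where $N_0\to\infty$. In Steps 1 and 2, the constants $C$ do not depend on $M$ or $N_0$.

Let $\AAA_k(\Lambda)$ be the $\Q$-algebra generated by the identity and the integral matrices $\gamma$ with
$$|\gamma|\leq2^k,\qquad\Delta(\gamma)\leq2^{k-N}.$$
These algebras increase with $k$, they have dimension at most $d^2$, and
\begin{equation}\label{E:conj}
a^t\AAA_k(\Lambda)a^{-t}\subset\AAA_{k+|t|}(a^t\Lambda).
\end{equation}
By the pigeonhole principle, there is $k=M^iN_0$, with $0\leq i<L$, such that $\AAA_k(\Lambda)=\AAA_{Mk}(\Lambda)$ outside a set of measure $0.01$. We call such lattices \emph{stable}.

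Put $t:=Mk/2$. Suppose that $\Lambda$ and $a^t\Lambda$ are both stable, and write $\AAA:=\AAA_k(\Lambda)$. Applying \eqref{E:conj} in both directions gives
\begin{equation}\label{E:same}
a^t\AAA a^{-t}=\AAA_k(a^t\Lambda).
\end{equation}

\emph{Step 2: $\AAA$ is a field.} The algebra $\AAA$ has a basis of products of at most $d^2$ generators. These are integral matrices $\gamma_i$ with $|\gamma_i|\leq2^{Ck}$ and $\Delta(\gamma_i)\leq2^{Ck-N}$. If there were $d^2$ of them, Cramer's rule would give $\Delta(g)\leq2^{Ck-N}|g|$ for every real matrix $g$. This is absurd for large $M$. So $\AAA$ is not the full matrix algebra.

Suppose that $\AAA$ is not simple. We construct a proper nonzero subspace $U$ of $\Lambda\otimes\Q$ which is spanned by vectors of $\Lambda$ of length at most $2^{Ck}$.

If the radical of $\AAA$ is nonzero, let $U$ be the span of the images of its elements. The radical is the kernel of the trace form, so it has an integral basis of norm at most $2^{Ck}$.

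If the radical is zero, let $U$ be the image of a central idempotent $e\neq0,I$. The trace of $e\gamma_i$ is the trace of $\gamma_i$ on $U$, so it is an integer of size at most $2^{Ck}$. The trace form is nondegenerate. Hence, by Cramer's rule, a nonzero multiple of $e$ is integral and has norm at most $2^{Ck}$.

By \eqref{E:same}, the same argument applies to $a^tU$ and the lattice $a^t\Lambda$. So the wedge $v$ of a basis of $U\cap\Lambda$ satisfies
$$|v|\leq2^{Ck},\qquad|a^tv|\leq2^{Ck}.$$
If $j=\dim U$, the eigenvalues of $a$ on $\bigwedge^j\R^d$ have the form $2^{i-mj/d}$ with $i\in\Z$. Since $d$ is prime and $0<j<d$, every exponent has modulus at least $1/d$. It follows that
$$|a^{t/2}v|\leq2^{Ck-t/(2d)}.$$
For large $M$, this tends to $0$ as $N_0\to\infty$. But $a^{t/2}v$ is a nonzero wedge of vectors of a lattice in $\supp\mu$, so its norm is bounded below. We fix $M$ so that this is a contradiction.

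Thus $\AAA$ is the algebra of $j\times j$ matrices over a division algebra $\mathbb D$, and $j\dim_\Q\mathbb D$ divides $d$. As $\AAA$ is not the full matrix algebra, $j=1$ and $\dim_\Q\mathbb D\in\{1,d\}$. The dimension of $\mathbb D$ over its center is a square, so $\AAA=\mathbb D$ is a number field.

\emph{Step 3: too many units.} Note that $N\leq2M^Lt$. Apply Lemma \ref{L:trap} with $\eps$ small in terms of $M$ and $\delta$. By Markov's inequality and \eqref{E:dim}, we can choose $x$ with two properties. First, $\Lambda:=x(0)$ and $a^t\Lambda$ are stable. Second, half of the mass of $\UU(x)$ consists of points $y$ such that $y(t)$ lies in one of the pieces, and the ball of radius $2^{-t}$ about $y$ has mass at most $2^{-(\delta-\eps)t}$. Choosing the most popular piece, we obtain a bounded $2^{-t}$-separated set $F\subset V^u$, with at least $2^{\delta t/2}$ elements, such that all the lattices $a^tu(\xi)\Lambda$ with $\xi\in F$ lie in that piece.

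Fix $\xi\in F$. For each $\xi'\in F$, write $a^tu(\xi)\Lambda=h\,a^tu(\xi')\Lambda$ with $h$ as in Lemma \ref{L:trap}, and put
$$\gamma:=u(-\xi)\,a^{-t}ha^t\,u(\xi').$$
Then $\gamma\Lambda=\Lambda$ and $|\gamma|\leq C2^t$. Since $u(V^u)\subset H$, we also have $\Delta(\gamma)\leq C2^{t-N}$. Hence $\gamma\in\AAA_{Mk}(\Lambda)=\AAA$. The plane $\gamma^{-1}u(-\xi)(0\oplus\R^n)$ is the graph of a matrix $-\xi'+O(2^{-t})$, so $\gamma$ determines $\xi'$ up to boundedly many choices.

We have found at least $2^{\delta t/2}/C$ units of the field $\AAA$, all of whose conjugates have modulus at most $C2^t$. But in a number field of degree at most $d$ there are only $O(t^d)$ such units, with a constant depending only on $d$. Indeed, only finitely many algebraic integers of degree at most $d$ have all their conjugates of modulus at most $2$. So the number of roots of unity is bounded, and the nonzero vectors of the logarithmic lattice of units are bounded away from zero. This contradiction proves the proposition.
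\end{proof}

\section{The continuity of dimension}\label{S:cont}

\subsection{The upper bound}
For a closed set $S\subset X$, let $\delta(S)$ be the supremum of $\delta(\mu)$ over the ergodic measures carried by $S$, with $\delta(S):=0$ if there are none. To handle excursions to the cusp, we use the following case of \cite[Theorem 1.5]{KKLM}. The uniformity of the constant comes from the explicit formula in the remark which follows that theorem.

\begin{lemma}[\cite{KKLM}]\label{L:kklm}
For every $\eps>0$ there is a compact set $Q_0\subset X$ with the following property. For every compact set $Q$ there is $C$ such that, for all $\Lambda\in Q$ and $L\geq1$, the set
$$\{\xi:\ |\xi|<1,\ a^tu(\xi)\Lambda\notin Q_0\text{ for }0<t<L\}$$
is covered by $C2^{(\delta_0+\eps)L}$ balls of radius $2^{-L}$.
\end{lemma}

\begin{proposition}\label{P:upper}
Let $S_1\supset S_2\supset\cdots$ be closed subsets of $X$, with intersection $S$. Then
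$$\lim_{j\to\infty}\dim_PE(S_j)\leq\max\{\delta_0,\delta(S)\}.$$
If $S_1$ is compact, then the limit is at most $\delta(S)$.
\end{proposition}

\begin{proof}
Suppose that $\dim_PE(S_j)>\delta'\geq0$ for all $j$. The packing dimension of a countable union is at most the supremum of the upper box dimensions of its members. So there are times $t_j\geq1$ and $N_j\geq jt_j$, and $2^{-N_j}$-separated sets $F_j$ of diameter at most $1$, such that $\#F_j\geq2^{\delta'N_j}$ and $a^t\Lambda_\alpha\in S_j$ for $\alpha\in F_j$ and $t\geq t_j$.

Let $\mu_j$ be the average of the point masses at $a^t\Lambda_\alpha$, over $\alpha\in F_j$ and $0\leq t<N_j$. Along a subsequence, $\mu_j$ converges on the one-point compactification of $X$ to an invariant probability measure $\bar\mu$, which is carried by $S\cup\{\infty\}$.

Fix $\eps>0$. Choose a compact set $Q$, with $\bar\mu(\partial Q)=0$, which contains $Q_0$ and all the lattices $\Lambda_\alpha$. If $S_1$ is compact, let $Q$ contain it too. Let $\eps_0<1$ be much smaller than the injectivity radius on $Q$. Given $l\geq1$, divide $Q$ into finitely many cells with null boundaries, so small that the following holds: if $\Lambda$ and $u(\xi)\Lambda$ lie in one cell and $|\xi|\leq\eps_0$, then $|\xi|\leq\eps_02^{-l}$. Together with the complement of $Q$, the cells form a partition $\PPP$. Let $\mathcal O_l$ be the set of points whose orbit lies outside $Q$ during some interval of $l$ consecutive times containing $0$.

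We count the elements of $F_j$ with a given itinerary over $0\leq t<N_j$. First divide them into a bounded number of clusters of diameter at most $\eps_0$. Suppose that a cluster has diameter at most $\eps_02^{-t}$ at the time $t$ of a visit to $Q$. Let $t+L$ be the time of the next visit, or $N_j$ if there is none. If $L\leq l$, the diameter is automatically at most $\eps_02^{-t-L}$. If $L>l$, Lemma \ref{L:kklm} divides the cluster into $C2^{(\delta_0+\eps)L}$ clusters of that diameter, with $C$ independent of $l$. This second case occurs at most $N_j/l$ times. At the end, every cluster is a single point. So the number of elements with the same itinerary as $\alpha$ has binary logarithm at most
$$C+CN_j/l+(\delta_0+\eps)\,\#\{0\leq t<N_j:\ a^t\Lambda_\alpha\in\mathcal O_l\}.$$

Now $\log_2\#F_j$ is the entropy, in bits, of the itinerary of a uniformly chosen $\alpha\in F_j$, plus the mean of this logarithm. By Misiurewicz's argument for the variational principle \cite{Mi}, we obtain
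$$\delta'\leq\frac{h_{\bar\mu}(a,\PPP)}{\log2}+(\delta_0+\eps)\,\bar\mu(\mathcal O_l)+\frac Cl.$$
Let $\chi$ be the total mass of the ergodic components of $\bar\mu$ which give positive measure to $Q$. The other components have zero entropy with respect to $\PPP$, so the first term is at most $\chi\delta(S)$. By recurrence, $\bar\mu(\mathcal O_l)\to1-\chi$ as $l\to\infty$. Hence
$$\delta'\leq\chi\delta(S)+(1-\chi)(\delta_0+\eps).$$
This proves the first statement. If $S_1$ is compact, then $\chi=1$, which proves the second.
\end{proof}

\subsection{The proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:DI}]
Let $c\geq0$, and put $\delta_c:=\max\{\delta_0,\delta(\{f_+\leq c\})\}$. By \eqref{E:dani}, we have $\DI(c')\subset E(\{f_+\leq c''\})$ whenever $c'<c''$. So Proposition \ref{P:upper} gives
\begin{equation}\label{E:up}
\lim_{c'\downarrow c}\dim_P\DI(c')\leq\delta_c.
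\end{equation}
For $c=0$, the right side is $\delta_0=\dim_H\DI(0)$, and there is nothing more to prove. For $c>0$, we claim that
\begin{equation}\label{E:down}
\lim_{c'\uparrow c}\dim_H\DI(c')\geq\delta_c.
\end{equation}
The left side is at least $\delta_0$, because $\DI(c')\supset\DI(0)$. Let $\mu$ be an ergodic measure on $\{f_+\leq c\}$ with $\delta(\mu)>\delta_0$. It is nondegenerate by Proposition \ref{P:large}, and so it is slowly recurrent in $\{f_+<c\}$ by Proposition \ref{P:slow}. If $K$ is a compact subset of $\{f_+<c\}$, then $E(K)\subset\DI(c')$ for some $c'<c$. By Theorem \ref{T:approx}, the left side of \eqref{E:down} is at least $\delta(\mu)$. This proves the claim.

Both dimensions are nondecreasing in $c$, and $\dim_H\leq\dim_P$. So \eqref{E:up} and \eqref{E:down} show that they are equal to $\delta_c$ and continuous at $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Bad}]
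Let $c>0$, and now put $\delta_c:=\delta(\{f_-\geq c\})$. The sets $\{f_-\geq c'\}$ with $c'>0$ are compact. So \eqref{E:dani} and Proposition \ref{P:upper} give
$$\lim_{c'\uparrow c}\dim_P\Bad(c')\leq\delta_c.$$
If $\mu$ is a nondegenerate ergodic measure on $\{f_-\geq c\}$, then Proposition \ref{P:slow} and Theorem \ref{T:approx} give
$$\lim_{c'\downarrow c}\dim_H\Bad(c')\geq\delta(\mu).$$
If $m+n$ is prime, this applies to every ergodic measure of positive entropy on $\{f_-\geq c\}$, by Proposition \ref{P:prime}. Hence the last limit is at least $\delta_c$, and by monotonicity both dimensions are equal to $\delta_c$ and continuous at $c$. For arbitrary $m,n$, it applies whenever $\delta(\mu)>\delta_0$, by Proposition \ref{P:large}. This gives the same conclusion for the maxima with $\delta_0$.
\end{proof}

\end{document}
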